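\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\parskip=\smallskipamount
\def\IR{\mathbb{R}}
\def\IC{\mathbb{C}}

\begin{document}
\title[Bridge index and Maslov index of Reeb orbits]%
{Bridge index and Maslov index of Reeb orbits on boundaries of
convex bodies in $\mathbb{R}^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be the boundary of a compact strictly convex body in
$\IR^4$. We show that the bridge index of a periodic Reeb orbit on
$\Sigma$ is at most a universal constant times its Maslov index. No
pinching of the principal curvatures is assumed, and the linear growth
is optimal. We also show that every positive torus knot occurs as an
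orbit of Maslov index 3 on some dynamically convex hypersurface. Thus
there are dynamically convex Reeb flows which are not smoothly orbit
equivalent to the Reeb flow on any strictly convex hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

Equip $\IR^4=\IC^2$ with the euclidean inner product $\langle,\rangle$,
the complex structure $J$ and the \emph{symplectic form}
$\omega_0(u,v)=\langle Ju,v\rangle$. Let $\Sigma$ be a smooth compact
hypersurface which is star-shaped about the origin. The one-form
\[(\lambda_0)_x=\frac12\,\omega_0(x,\cdot)\]
induces a \emph{contact form} $\lambda$ on $\Sigma$, with contact bundle
$\xi=\ker\lambda$. The trajectories of its \emph{Reeb flow} are the
integral curves of $JN$, where $N$ is the outer unit normal of $\Sigma$.

A periodic Reeb orbit $\gamma$, always traversed once, is a knot in the
three-sphere $\Sigma$. Its \emph{action} $A(\gamma)=\int_\gamma\lambda$ is
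its period. Its \emph{Maslov index} $\mu(\gamma)$ is the Conley--Zehnder
index of the linearized flow in a global trivialization of $\xi$. For
degenerate orbits we use the lower semicontinuous extension of this
index, as in \cite{HWZ98}. None of these invariants depends on the choice
of the origin. We call a convex body and its boundary \emph{strictly
convex} if the boundary is smooth and has positive principal curvatures.

Every knot type occurs as a Reeb orbit on a star-shaped hypersurface
\cite{EG00}, but convexity imposes restrictions. Hofer, Wysocki and
Zehnder \cite{HWZ98} proved that a strictly convex hypersurface is
\emph{dynamically convex}, which means that all periodic orbits and their
iterates have Maslov index at least three. They deduced that some orbit
bounds a disc-like global surface of section.

Hainz and Hamenst\"adt \cite{HH} related the topology of an orbit to its
Maslov index. If the principal curvatures $a\geq b\geq c$ satisfy
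$a\leq b+c$, then an orbit of index three has self-linking number $-1$,
and it is unknotted \cite{H07}. Abbondandolo, Edtmair and Kang \cite{AEK}
obtained the same conclusions without pinching for orbits of minimal
action. Hryniewicz, Salom\~ao and Siefring \cite{HSS} found transverse
knot types which do not occur on any dynamically convex hypersurface.

Our first goal is to show that on every strictly convex hypersurface, the
Maslov index of every periodic orbit controls how knotted it is. The
\emph{bridge index} $b(L)$ of a link $L\subset S^3$ is the smallest number
of local maxima of the standard height function on a link isotopic to $L$.
By Milnor's theorem \cite{M50}, the total curvature of an orbit $\gamma$
on a convex hypersurface is at least $2\pi b(\gamma)$. Under the pinching
condition, the estimates in Section 4 of \cite{HH} bound the total
curvature of a non-degenerate orbit by $(\mu(\gamma)+1)\pi$. In the
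following result there is no assumption on the curvature beyond its
positivity.

\begin{theorem}\label{thm1}
There is a number $C>0$ with the following property. Let $\Sigma$ be the
boundary of a compact strictly convex body in $\IR^4$, and let $A_{\min}$
be the smallest action of a periodic Reeb orbit on $\Sigma$. Then any
distinct periodic Reeb orbits $\gamma_1,\dots,\gamma_k$ on $\Sigma$ satisfy
\[b(\gamma_1\cup\dots\cup\gamma_k)\leq
C\sum_{i=1}^k\min\Bigl\{\mu(\gamma_i)-2,\
\frac{A(\gamma_i)}{A_{\min}}\Bigr\}.\]
\end{theorem}

In particular, the knot group of an orbit $\gamma$ is generated by at
most $C\mu(\gamma)$ meridians. The $(p,q)$-torus knot has bridge index
$\min\{p,q\}$ \cite{S54}, so it can occur only with Maslov index at least
$\min\{p,q\}/C$.

Both bounds in the theorem have the optimal order of growth. Namely,
there is an ellipsoid carrying the $(p,p+1)$-torus knot with Maslov index
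$4p+1$ and action $(p+1)A_{\min}$. Moreover, the bridge index cannot be
replaced by the genus or the self-linking number, since these are
unbounded for orbits of Maslov index at most $9$ (Proposition
\ref{genus}). On the other hand, the constant $C$ given by our proof is
very large. We do not determine its optimal value, and the theorem does
not identify the knot types of small index.

Our second result shows that Theorem \ref{thm1} depends on convexity and
not just on dynamical convexity.

\begin{theorem}\label{thm2}
For all coprime integers $p,q\geq 2$ there is a dynamically convex
star-shaped hypersurface $\Sigma_{p,q}\subset\IR^4$ which carries the
$(p,q)$-torus knot as a non-degenerate periodic Reeb orbit of Maslov
index $3$.
\end{theorem}

Chaidez and Edtmair \cite{CE22} were the first to find dynamically convex
contact forms which do not come from convex hypersurfaces. Their
criterion compares the Ruelle invariant with the volume and the minimal
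action, and these quantities change when the flow is reparametrized.
Theorem \ref{thm1} gives a criterion which only depends on the foliation
by orbits.

\begin{cor}
If $\min\{p,q\}>C$, then no diffeomorphism from $\Sigma_{p,q}$ onto a
strictly convex hypersurface in $\IR^4$ maps Reeb orbits to Reeb orbits.
\end{cor}

The proof of Theorem \ref{thm1} does not estimate the total curvature.
The Maslov index bounds the length of the part of an orbit which lies
near an orbit $\gamma_0$ of minimal action, and this bounds the knotting
there. We have no such control far away from $\gamma_0$. However,
$\gamma_0$ is a braid axis for all other orbits, and this prevents the
far part from adding to the bridge index.

In Section 2 we establish the topological statements needed for this
argument. In Section 3 we bound the length of an orbit in a ball by its
Maslov index. Theorem \ref{thm1} is proved in Section 4. Section 5
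contains the examples and the proofs of Theorem \ref{thm2} and the
corollary.

\section{Bridge index and trivial tangles}

In this section we estimate the bridge index of a link from a
decomposition of $S^3$ into balls. All links, surfaces and balls are
piecewise smooth, and links are unoriented. We shall use the fact that
passing to a sublink does not increase the bridge index.

\begin{definition}
A \emph{tangle} in a closed three-ball $B$ is a compact properly embedded
one-manifold $T\subset B$, possibly empty. It is \emph{trivial} if it
consists of arcs, and if there are disjoint embedded discs in $B$, one
for each arc, each bounded by this arc and an arc in $\partial B$.
\end{definition}

If a properly embedded disc disjoint from $T$ cuts $B$ into two balls
with trivial tangles, then $T$ is trivial.

A \emph{cell} is a compact convex three-dimensional polytope. The
endpoints of a tangle in a cell are required to be interior points of
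two-dimensional faces, and the tangle is required to be transverse to
these faces.

\begin{lemma}\label{monotone}
Let $T$ be a smooth tangle in a cell $P$. Let $\ell=a/b$, where $a,b$ are
affine functions and $b>0$ on $P$. If $\ell\vert T$ has no critical
point, then $T$ is trivial.
\end{lemma}
\begin{proof}
The tangle $T$ has no closed component. After a projective transformation
we may assume that $\ell$ is affine. After a small perturbation of
$\ell$, its values at the vertices of $P$ and at the endpoints of $T$ are
all distinct.

For $y>\min\ell$ the set $P_y=P\cap\{\ell\leq y\}$ is a ball, and it is
disjoint from $T$ if $y$ is close to $\min\ell$. As $y$ increases, the
homeomorphism type of the pair $(P_y,T\cap P_y)$ changes only when $y$
passes the lower endpoint of an arc of $T$. (At an upper endpoint, an
endpoint of $T\cap P_y$ merely moves from the top face of $P_y$ to a side
face.) At a lower endpoint, a short arc is added which is parallel to the
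boundary within a small ball disjoint from the other arcs. This preserves
triviality.
\end{proof}

A \emph{cell decomposition} of the boundary of a convex polytope
$Q\subset\IR^4$ is a finite covering of $\partial Q$ by cells with
disjoint interiors. A link in $\partial Q$ is \emph{in general position}
if it meets the boundary of each cell only transversely, at interior
points of two-dimensional faces. These points are its \emph{crossing
points}.

\begin{lemma}\label{cells}
Let $\Lambda\subset\partial Q$ be a link in general position with $n$
crossing points. If $\Lambda$ meets each cell in a trivial tangle, then
$b(\Lambda)\leq n$.
\end{lemma}
\begin{proof}
Choose a linear function $h$ on $\IR^4$ which takes distinct values at
all vertices of all cells. Its restriction to $\partial Q$ is conjugate
to the standard height function on $S^3$.

Let $P$ be a cell. The minimum of $h\vert P$ is attained only at a
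vertex. Hence there is an interior point $q\in P$ which is lower than all
endpoints of $T=\Lambda\cap P$. Let $P_0\subset{\rm int}\,P$ be a small
box centered at $q$ whose top face lies in a level of $h$. We take $P_0$
so flat that the segments from $q$ to the endpoints of $T$ leave $P_0$
through the interior of the top face.

The rays from $q$ give a product structure on $P-{\rm int}\,P_0$. Thus
$T$ is isotopic, with fixed endpoints, to the union of a trivial tangle
$T_0\subset P_0$ with the parts of these segments outside $P_0$. The
tangle $T_0$ is parallel to a system of disjoint arcs in $\partial P_0$.
Since its endpoints lie in the top face, these arcs can be isotoped into
the top face. Pushing them down slightly, we obtain a position of $T_0$
in which $h$ has one local minimum on each arc and no interior local
maximum.

After doing this in every cell, the local maxima of $h$ on the link are
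precisely the $n$ crossing points.
\end{proof}

In our application there will be two cells whose tangles are not known to
be trivial. To deal with them we use the following structure.

\begin{definition}\label{axis}
A component $\alpha$ of a link $\Lambda\subset S^3$ is an \emph{axis} if
the universal covering of $S^3-\alpha$ can be identified with
$\IR^2\times\IR$ in such a way that the preimage of $\Lambda-\alpha$ is a
finite union of vertical lines $\{x\}\times\IR$.
\end{definition}

For the remainder of this section let $\Lambda$ be a link with axis
$\alpha$. No component of $\Lambda-\alpha$ is contractible in
$S^3-\alpha$, so no ball in $S^3-\alpha$ contains a component of
$\Lambda$.

\begin{lemma}\label{incompressible}
Let $B\subset S^3-\alpha$ be a ball whose boundary is transverse to
$\Lambda$ and meets $\Lambda$. If the punctured sphere
$\partial B-\Lambda$ is incompressible in $S^3-\Lambda$, then
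$\Lambda\cap B$ is a trivial tangle.
\end{lemma}
\begin{proof}
Lift $B$ to a ball $\tilde B\subset\IR^2\times\IR$ with boundary $S$, and
let $\tilde\Lambda$ be the preimage of $\Lambda-\alpha$. By the loop
theorem, $\partial B-\Lambda$ is $\pi_1$-injective in $S^3-\Lambda$.
Therefore $S-\tilde\Lambda$ is $\pi_1$-injective in the complement of
$\tilde\Lambda$.

Choose a line of $\tilde\Lambda$ which meets $S$. It bounds an embedded
half-plane $H$ which is transverse to $S$ and whose interior is disjoint
from $\tilde\Lambda$. Then $S\cap H$ consists of circles and of at least
one arc. Each circle is contractible in the interior of $H$ and hence
bounds a disc in $S-\tilde\Lambda$. By surgery of $H$ along innermost such
discs we remove all circles.

An outermost arc $\beta$ of $S\cap H$ now cuts off a disc
$\Delta\subset H$ whose interior is disjoint from $S$. Let $c$ be the
boundary of a small neighborhood of $\beta$ in $S$. On one side of $c$
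there are exactly two punctures. Moreover, $c$ bounds a disc in the
complement of $\tilde\Lambda$, namely the frontier of a small
neighborhood of $\Delta$ on the side of $S$ which contains $\Delta$. By
$\pi_1$-injectivity there is no puncture on the other side of $c$.

Thus $S$ meets $\tilde\Lambda$ in just two points. Since the ends of the
line are outside $\tilde B$, the set $\tilde\Lambda\cap\tilde B$ is the
segment between these points. It follows that $\Delta\subset\tilde B$,
and $\Delta$ shows that the tangle is trivial.
\end{proof}

A \emph{ball system} is a finite, possibly empty, collection of disjoint
closed balls in $S^3-\alpha$ whose boundaries are transverse to
$\Lambda$. A \emph{filling} of the system is a link obtained from
$\Lambda$ by replacing, for each ball $B$, the tangle $\Lambda\cap B$ by
some trivial tangle in $B$ with the same endpoints.

The next proposition is the main result of this section. The idea that
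the bridge index is governed by incompressible punctured spheres is
familiar from thin position, see \cite{T97}.

\begin{proposition}\label{filling}
Let $\Lambda$ be a link with an axis. If there is a ball system all of
whose fillings have bridge index at most $n$, then $b(\Lambda)\leq n$.
\end{proposition}
\begin{proof}
Balls whose boundaries miss $\Lambda$ are disjoint from $\Lambda$ and can
be discarded. For any other ball $B$, the number $p(B)$ of points in
$\partial B\cap\Lambda$ is positive and even. Call a system of such balls
\emph{good} if all its fillings have bridge index at most $n$. Choose a
good system which minimizes the \emph{complexity} $\sum_B(p(B)-1)$. We
claim that all punctured spheres $\partial B-\Lambda$ of this system are
incompressible in $S^3-\Lambda$. By Lemma \ref{incompressible}, the link
$\Lambda$ is then itself a filling, and the proposition follows.

Assume that the claim is false. Among the compressing discs for these
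punctured spheres choose one, $D$, whose interior meets the spheres
transversely in the smallest number of circles. This number is zero.
Indeed, if some circle bounds a disc in its punctured sphere, then
surgery of $D$ along an innermost such disc reduces the number.
Otherwise a circle which is innermost in $D$ bounds a better compressing
disc.

Let $B$ be the ball with $\partial D\subset\partial B$. The curve
$\partial D$ cuts $\partial B$ into two discs $\Delta',\Delta''$. Each of
them contains a positive number of points of $\Lambda$. These numbers are
even, because each of the discs forms a sphere together with $D$.

Assume first that $D\subset B$. Removing a thin neighborhood of $D$ from
$B$ leaves two balls, and replacing $B$ by them lowers the complexity by
one. Trivial tangles in the two balls combine to a trivial tangle in $B$.
So every filling of the new system is a filling of the old one, and the
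new system is good. This contradicts minimality.

Now assume that $D$ lies outside $B$. The spheres $D\cup\Delta'$ and
$D\cup\Delta''$ bound balls $Y',Y''$ such that $B,Y',Y''$ have disjoint
interiors and cover $S^3$. The axis lies in the interior of one of
$Y',Y''$, say of $Y'$. Each ball of the system other than $B$ lies in the
interior of $Y'$ or of $Y''$. The ball $B^+=B\cup Y''$ is disjoint from
$\alpha$, and $0<p(B^+)<p(B)$. Together with the balls contained in $Y'$
it forms a system of smaller complexity. It remains to check that this
system is good.

Let $\Lambda'$ be a filling of the new system. Choose a properly embedded
disc $D'\subset B$ with $\partial D'=\partial D$. It cuts $B$ into balls
$B',B''$ with $\Delta'\subset\partial B'$ and
$\Delta''\subset\partial B''$. The ball $B^+$ is obtained from $B'$ by
attaching the ball $B''\cup Y''$ along $D'$. Hence after an isotopy in
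$B^+$ with fixed endpoints we may assume that $\Lambda'\cap B^+$ is a
trivial tangle in $B'$, disjoint from $D'$.

Now add to $\Lambda'$ the part of $\Lambda\cap Y''$ outside the balls of
the old system. Close it up with arbitrary trivial tangles in $B''$ and
in the balls contained in $Y''$. The result is a filling of the old
system which contains $\Lambda'$ as a sublink. Therefore
$b(\Lambda')\leq n$, and again we have a contradiction.
\end{proof}

\section{Maslov index and length of Reeb orbits}

In this section $K\subset\IR^4$ is a compact strictly convex body with
boundary $\Sigma$ which contains the origin in its interior. We write
$B(R)$ for the closed euclidean ball of radius $R$ about the origin. Our
goal is to show that an orbit which spends a long time in $B(R)$ has
large Maslov index.

Lower bounds for the index in terms of the period and a lower curvature
bound are classical, see \cite{E90}. We need an estimate which involves
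no curvature and which only sees a part of the orbit. It will follow from
a choice of test loops for which the curvature terms cancel.

Let $H$ be the function which is homogeneous of degree two and equals one
on $\Sigma$. The Reeb vector field is $J\nabla H$. Let
$\gamma:[0,T]\to\Sigma$ be a periodic orbit of period $T$, and let $S(t)$
be the Hessian of $H$ at $\gamma(t)$. This matrix is positive definite,
and
\begin{equation}\label{linear}
\gamma'=JS\gamma,\qquad\gamma''=JS\gamma',\qquad
\omega_0(\gamma,\gamma')=2.
\end{equation}
The second variation of Clarke's dual action functional is the quadratic
form
\[\mathcal{Q}(\zeta)=\int_0^T\bigl(\langle S^{-1}J\zeta',J\zeta'\rangle
-\omega_0(\zeta,\zeta')\bigr)\,dt\]
on the space of $H^1$-loops $\zeta:\IR/T\mathbb{Z}\to\IR^4$ modulo
constants. The following fact is well known, see \cite{E90} and Chapter
15 of \cite{L02}. We recall how the normalization arises.

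\begin{lemma}\label{ekeland}
The Morse index of $\mathcal{Q}$ equals $\mu(\gamma)-3$.
\end{lemma}
\begin{proof}
Let $\Phi(t)\in Sp(4,\IR)$ be the fundamental solution of $x'=JSx$. By
Section I.4 of \cite{E90}, the Morse index of $\mathcal{Q}$ is
\[i=\sum_{0<t<T}\dim\ker(\Phi(t)-{\rm Id}).\]
As $S$ is positive definite, so are all crossing forms of $\Phi$. By the
crossing formula \cite{RS93}, the lower semicontinuous Conley--Zehnder
index of $\Phi$ equals $2+i$.

The position vector, the Reeb vector field and a trivialization of $\xi$
define a symplectic frame of $\IR^4$, up to a constant normalization, on
the simply connected manifold $\Sigma$. By (\ref{linear}), in this frame
$\Phi$ is the direct sum of a constant path in $SL(2,\IR)$, of index
$-1$, and of the linearized Reeb flow on $\xi$. Hence
$2+i=\mu(\gamma)-1$.
\end{proof}

\begin{lemma}\label{test}
Let $I\subset[0,T]$ be a compact interval. Let $f:[0,T]\to\IR$ be a
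Lipschitz function which vanishes outside $I$ and at the endpoints of
$I$, and assume that
\begin{equation}\label{constraints}
\int_If\,dt=0,\qquad\int_If\gamma'\,dt=0.
\end{equation}
Then there is an $H^1$-loop $\zeta$ supported in $I$ with
\[\mathcal{Q}(\zeta)=-2\int_If^2\,dt-
\iint_{s<t}f'(s)f'(t)\,\omega_0(\gamma(s),\gamma(t))\,ds\,dt.\]
\end{lemma}
\begin{proof}
Define
\[g(t)=-\int_0^tf,\qquad Y(t)=\int_0^tf\gamma',\qquad
Z(t)=\int_0^tf'\gamma=f(t)\gamma(t)-Y(t).\]
By (\ref{constraints}) these functions are supported in $I$. Put
$\zeta=Y+g\gamma'$. Then $\zeta'=g\gamma''$, and (\ref{linear}) shows that
\[\langle S^{-1}J\zeta',J\zeta'\rangle=g^2\langle S\gamma',\gamma'\rangle
=g^2\omega_0(\gamma',\gamma'').\]
Since
$\omega_0(\zeta,\zeta')=g\,\omega_0(Y,\gamma'')+g^2\omega_0(\gamma',\gamma'')$,
the terms containing $S$ cancel. Integration by parts yields
\[\mathcal{Q}(\zeta)=-\int g\,\omega_0(Y,\gamma'')
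=-\int f\,\omega_0(Y,\gamma')=-\int\omega_0(Y,Y').\]
Using $Y=f\gamma-Z$, $Y'=f\gamma'$, $Z'=f'\gamma$ and integrating by parts
once more, we obtain
\begin{align*}
\int\omega_0(Y,Y')&=2\int f^2-\int\omega_0(Z,Y')\\
&=2\int f^2+\int\omega_0(Z',f\gamma-Z)
=2\int f^2+\int\omega_0(Z,Z').
\end{align*}
The last integral is the double integral in the statement.
\end{proof}

\begin{proposition}\label{length}
For every $R>0$, the orbit $\gamma$ spends time at most
$9\pi^2R^2(\mu(\gamma)-2)$ in $B(R)$. If $B(1)\subset K$, then
\[{\rm length}(\gamma)\leq 2A(\gamma),\qquad
{\rm length}(\gamma\cap B(R))\leq18\pi^2R^2(\mu(\gamma)-2).\]
\end{proposition}
\begin{proof}
Let $k=\mu(\gamma)-2\geq1$, and let $\sigma(t)$ be the measure of the set
of times in $[0,t]$ at which $\gamma$ lies in $B(R)$. Suppose that
$\sigma(T)=k\tau$ with $\tau>9\pi^2R^2$. Divide $[0,T]$ into $k$
consecutive intervals on each of which $\sigma$ increases by $\tau$.

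Let $I=[t_0,t_1]$ be one of these intervals. For a function $F$ in the
six-dimensional space spanned by $r\mapsto\sin(j\pi r/\tau)$,
$1\leq j\leq6$, define
\[f(t)=F(\sigma(t)-\sigma(t_0))\quad(t\in I),\qquad
f(t)=0\quad(t\notin I).\]
The equations (\ref{constraints}) are five linear conditions on $F$, so
they have a solution $F\neq0$. With norms taken in $L^2[0,\tau]$ we have
$\int f^2\geq\Vert F\Vert^2$ and
\[\Bigl(\int\vert f'\vert\Bigr)^2=\Bigl(\int_0^\tau\vert F'\vert\Bigr)^2
\leq\tau\Vert F'\Vert^2\leq\frac{36\pi^2}{\tau}\Vert F\Vert^2.\]
Moreover, $f'$ vanishes at times at which $\gamma$ lies outside $B(R)$,
and $\vert\omega_0\vert\leq R^2$ on $B(R)\times B(R)$. Lemma \ref{test}
therefore gives a loop $\zeta$ supported in $I$ with
\[\mathcal{Q}(\zeta)\leq
\Bigl(-2+\frac{18\pi^2R^2}{\tau}\Bigr)\Vert F\Vert^2<0.\]

The $k$ loops obtained in this way are supported in intervals with
disjoint interiors, and hence they are orthogonal for $\mathcal{Q}$. So
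the Morse index of $\mathcal{Q}$ is at least $k$. This contradicts Lemma
\ref{ekeland} and proves the first assertion.

If $B(1)\subset K$, then $\langle x,N(x)\rangle\geq1$ on $\Sigma$. Thus
the Reeb vector field has length $2/\langle x,N(x)\rangle\leq2$, and the
length estimates follow.
\end{proof}

\section{Boundaries of compact strictly convex bodies}

In this section we prove Theorem \ref{thm1}. Let $K\subset\IR^4$ be a
compact strictly convex body with boundary $\Sigma$, and fix a periodic
Reeb orbit $\gamma_0$ of minimal action. We use the main result of
\cite{AEK}, which builds on \cite{HWZ98} and \cite{Hr14}.

\begin{theo*}[Abbondandolo, Edtmair and Kang]
The orbit $\gamma_0$ bounds a disc-like global surface of section. That
is, it bounds an embedded disc $D\subset\Sigma$ whose interior is
transverse to the Reeb flow and is met in both forward and backward time
by every other trajectory.
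\end{theo*}

It follows that $\Sigma-\gamma_0$ is the mapping torus of the return map
of ${\rm int}\,D$. If $\Psi_t$ is the Reeb flow, then
$(x,t)\mapsto\Psi_t(x)$ is the universal covering
${\rm int}\,D\times\IR\to\Sigma-\gamma_0$. The preimage of a periodic
orbit $\gamma\neq\gamma_0$ is $(\gamma\cap D)\times\IR$, a finite union of
vertical lines. Thus $\gamma_0$ is an axis, in the sense of Definition
\ref{axis}, of every link of periodic orbits which contains it.

Affine symplectic maps and dilations preserve knot types, Maslov indices
and ratios of actions. We use them to bring $K$ into a convenient
position. As in \cite{CE22}, the normalization starts from the John
ellipsoid.

\begin{lemma}\label{position}
After an affine symplectic map and a dilation, there are orthonormal
coordinates $(u,y)\in\IR^3\times\IR$ and a number $s\geq1$ such that
\[E\subset K\subset4E\quad\text{where}\quad
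E=\{\vert u\vert^2+y^2/s^2\leq1\},\]
and such that $A(\gamma_0)\leq16\pi$ and $\gamma_0\subset B(55)$.
\end{lemma}
\begin{proof}
By John's theorem, after a translation there is an ellipsoid $E$ centered
at the origin with $E\subset K\subset4E$. After a linear symplectic map
and a dilation, it has the normal form
\[E=\{(z,w)\in\IC^2\mid\vert z\vert^2/a^2+\vert w\vert^2\leq1\},
\qquad a\geq1.\]
Then $K$ is contained in the cylinder $\{\vert w\vert\leq4\}$. The minimal
action on the boundary of a strictly convex body equals its
Hofer--Zehnder capacity \cite{HZ94}, so $A(\gamma_0)\leq16\pi$.

Rotate the $z$-plane so that $\gamma_0$ contains a point $x_0$ with
${\rm Im}\,z=0$. Then apply the symplectic map which divides
${\rm Re}\,z$ by $a$ and multiplies ${\rm Im}\,z$ by $a$. Now $E$ has the
required form, with $y={\rm Im}\,z$, $u=({\rm Re}\,z,w)$ and $s=a^2$. The
point $x_0$ lies in $4E\cap\{y=0\}$, so $\vert x_0\vert\leq4$. Since
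$B(1)\subset K$, Proposition \ref{length} shows that $\gamma_0$ has length
at most $32\pi$. Hence $\gamma_0\subset B(4+16\pi)\subset B(55)$.
\end{proof}

From now on $K$ is in this position. Note that there is no upper bound
for $s$. We put
\[R=501,\qquad\delta=\frac1{4R}.\]

\begin{lemma}\label{cone}
Let $V\subset\IR^4$ be a convex cone such that $V\cap\Sigma\subset B(R)$
and such that any two unit vectors in $V$ have distance at most $\delta$.
For a unit vector $e\in V$, the function
\[\ell(x)=\frac{\omega_0(e,x)}{\langle e,x\rangle}\]
has positive derivative along the Reeb flow at every point of
$V\cap\Sigma$.
\end{lemma}
\begin{proof}
Let $x\in V\cap\Sigma$ and $N=N(x)$. As $\langle x,N\rangle\geq1$ and
$\vert x\vert\leq R$, we have
\[\omega_0(e,JN)=\langle e,N\rangle\geq\frac1R-\delta.\]
Moreover $\vert\omega_0(e,x)\vert\leq\delta\vert x\vert$ and
$\langle e,x\rangle\geq\vert x\vert/2$. Therefore
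\begin{align*}
\langle e,x\rangle^2\,d\ell(JN)
&=\omega_0(e,JN)\langle e,x\rangle-\omega_0(e,x)\langle e,JN\rangle\\
&\geq\vert x\vert\Bigl(\frac12\Bigl(\frac1R-\delta\Bigr)-\delta\Bigr)>0.
\qedhere
\end{align*}
\end{proof}

If $Q$ is a convex polytope containing the origin in its interior, then
we identify $\Sigma$ with $\partial Q$ by radial projection.

\begin{lemma}\label{decomposition}
There is a universal constant $C_1$ with the following property. For
every link $\Lambda\subset\Sigma$ of periodic Reeb orbits there are a
convex polytope $Q$ and a cell decomposition of $\partial Q$ such that
\begin{enumerate}
\item $\Lambda$ is in general position and has at most
$C_1\,{\rm length}(\Lambda\cap B(R))$ crossing points;
\item $\Lambda$ meets every cell in a trivial tangle, with the possible
exception of two cells which are disjoint from each other and from
$\gamma_0$.
\end{enumerate}
\end{lemma}
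\begin{proof}
Let $Q_0=[-1,1]^3\times[-120,120]$. It has two \emph{end facets}
$\{y=\pm120\}$ and six \emph{side facets}. Once and for all, divide all
eight facets into boxes so small that their radial projections to the
unit sphere $S^3$ have diameter at most $\delta$. Let $W\subset S^3$ be
the projection of the union of the boundaries of these boxes. Also fix an
open neighborhood $U$ of the identity in $SO(4)$ such that every $g\in U$
maps
\begin{align*}
&\text{the end facets into }\{\vert y\vert>110\Vert u\Vert_\infty\},\\
&\text{the side facets into }\{\vert y\vert<125\Vert u\Vert_\infty\}.
\end{align*}
These choices do not depend on $K$.

Let $c\subset S^3$ be the radial projection of $\Lambda\cap B(R)$. Since
$\Sigma$ lies outside the open unit ball,
${\rm length}(c)\leq{\rm length}(\Lambda\cap B(R))$. By Poincar\'e's
formula from integral geometry (see \cite{Ho93}), the Haar probability
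measure on $SO(4)$ satisfies
\[\int_{SO(4)}\#(c\cap gW)\,dg=
\frac{1}{4\pi^2}\,{\rm area}(W)\,{\rm length}(c).\]
For almost every $g$, the link $\Lambda$ is in general position with
respect to the rotated boxes. Hence we can choose such a $g\in U$ with
$\#(c\cap gW)\leq C_1\,{\rm length}(c)$, where $C_1$ only depends on $W$
and $U$. Put $Q=gQ_0$. We distinguish two cases.

If $s\leq110$, then $\Sigma\subset B(440)\subset B(R)$. We take all
rotated boxes as cells.

If $s>110$, then we take as cells the rotated boxes in the side facets
and the two undivided end facets of $Q$. The latter are the exceptional
cells. A point $(u,y)\in\Sigma$ over a side facet satisfies
$\vert u\vert\leq4$ and $\vert y\vert\leq500$, so it lies in $B(R)$. A
point $(u,y)\in\gamma_0$ satisfies $\vert y\vert\leq55<s/2$ and is not in
the interior of $E$. Thus $\vert u\vert^2>3/4$, whence
$\Vert u\Vert_\infty>1/2$ and $\vert y\vert<110\Vert u\Vert_\infty$. This
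shows that $\gamma_0$ is disjoint from the exceptional cells.

In both cases the part of $\Sigma$ over a non-exceptional cell lies in
$B(R)$. Every crossing point belongs to such a cell, and (1) follows. The
function $\ell$ of Lemma \ref{cone} is a quotient of linear functions and
is invariant under radial projection. So Lemma \ref{monotone} shows that
the tangle in a non-exceptional cell is trivial.
\end{proof}

We can now show that the bridge index is bounded by the length of the
part of the link near $\gamma_0$.

\begin{proposition}\label{main}
Every link $\Lambda\subset\Sigma$ of periodic Reeb orbits which contains
$\gamma_0$ satisfies
\[b(\Lambda)\leq C_1\,{\rm length}(\Lambda\cap B(R)).\]
\end{proposition}
\begin{proof}
Choose a cell decomposition as in Lemma \ref{decomposition}, and let $n$
be the number of crossing points. The orbit $\gamma_0$ is an axis of
$\Lambda$, and the exceptional cells, if there are any, form a ball
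system. A filling of this system has the same $n$ crossing points and
meets every cell in a trivial tangle. By Lemma \ref{cells} its bridge
index is at most $n$. Proposition \ref{filling} now shows that
$b(\Lambda)\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Proposition \ref{main} to
$\Lambda=\gamma_0\cup\gamma_1\cup\dots\cup\gamma_k$, where $\gamma_0$ may
coincide with one of the other orbits. Write
\[m_i=\min\{\mu(\gamma_i)-2,\ A(\gamma_i)/A_{\min}\}\geq1.\]
Proposition \ref{length} bounds the length of $\gamma_i\cap B(R)$ both by
$18\pi^2R^2(\mu(\gamma_i)-2)$ and by
$2A(\gamma_i)\leq32\pi A(\gamma_i)/A_{\min}$. Hence this length is at most
$18\pi^2R^2m_i$. The length of $\gamma_0$ is at most $32\pi$, and so
\[b(\gamma_1\cup\dots\cup\gamma_k)\leq b(\Lambda)\leq
C_1(32\pi+18\pi^2R^2)\sum_{i=1}^km_i.\qedhere\]
\end{proof}

\section{Torus knots of small Maslov index}

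In this section we construct the examples mentioned in the introduction.
The \emph{rotation number} $\rho(\gamma)$ of a periodic orbit is the mean
number of full turns which the linearized flow makes per period in a
global trivialization of $\xi$. It is homogeneous under iteration. Recall
that $\mu(\gamma)\geq3$ if and only if $\rho(\gamma)>1$, and that
$\mu(\gamma)\leq2\rho(\gamma)+1$. If $\rho(\gamma)$ is not an integer,
then $\gamma$ is non-degenerate and
$\mu(\gamma)=2\lfloor\rho(\gamma)\rfloor+1$ (see \cite{HWZ98,L02}).

For coprime $p,q\geq2$ consider the ellipsoid
\[\Sigma_0=\{(z,w)\in\IC^2\mid
\pi p\vert z\vert^2+\pi q\vert w\vert^2=1\}.\]
Its Reeb flow is $(z,w)\mapsto(e^{2\pi ipt}z,e^{2\pi iqt}w)$. The two
coordinate circles have actions $1/p$ and $1/q$ and rotation numbers
$(p+q)/p$ and $(p+q)/q$. Every other orbit is a $(p,q)$-torus knot of
action one, rotation number $p+q$ and Maslov index $2(p+q)-1$. For
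$q=p+1$ this shows that the bounds in Theorem \ref{thm1} have the optimal
order of growth.

To prove Theorem \ref{thm2} we twist this flow negatively about one of
the torus knots. Negative twists in invariant solid tori were used in a
similar way in \cite{ABHS18} and \cite{CE22}.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\gamma$ be an orbit of action one on $\Sigma_0$. Near $\gamma$ the
Reeb flow is a free circle action. By Darboux's theorem on the quotient,
a neighborhood of $\gamma$ is a solid torus $\IR/\mathbb{Z}\times D$ on
which
\[\lambda=dt+s\,d\theta.\]
Here $(r,\theta)$ are polar coordinates on the disc $D$ and
$s=r^2/2<s_0$. The horizontal lifts of the cartesian coordinate fields of
$D$ form a flow-invariant frame of $\xi$. Relative to a global
trivialization, this frame makes $p+q$ turns along a longitude and none
along a meridian.

Put $m=p+q-3/2$. Choose a smooth function $h:[0,s_0]\to[1,\infty)$ which
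equals one near $s_0$ and satisfies
\[h(0)\leq1+\frac1{4m},\qquad
-2\pi mh(0)=h'(0)\leq h'\leq0.\]
Such a function exists if $h(0)>1$ is taken sufficiently close to one.
View $h$ as a function on $\Sigma_0$ which equals one outside the solid
torus. The form $\lambda/h$ is the pull-back of the contact form on the
star-shaped hypersurface
\[\Sigma_{p,q}=\{x/\sqrt{h(x)}\mid x\in\Sigma_0\}.\]

In the solid torus, the Reeb vector field of $\lambda/h$ is
$(h-sh')\partial_t+h'\partial_\theta$. It is tangent to the tori
$s={\rm const}$, and an orbit makes
\[\nu(s)=\frac{h'}{2\pi(h-sh')}\]
turns in $\theta$ for each turn in $t$. Since $h-sh'\geq1$, we have
\[\nu(0)=-m,\qquad\nu(s)\geq-mh(0)\geq-m-\tfrac14.\]

For $s>0$ the linearized flow preserves $\partial_\theta$. The projection
of this vector to $\xi$ along the Reeb vector field is a positive
multiple of its horizontal lift. For $s=0$ the linearized flow is a
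rotation in the above frame, by $\nu(0)$ turns per period. Hence a
periodic orbit in the solid torus which makes $k\geq1$ turns in $t$ has
rotation number
\[k(p+q+\nu(s))\geq\tfrac54.\]
The orbits outside the solid torus are unchanged and have rotation number
greater than one. Thus $\Sigma_{p,q}$ is dynamically convex. The core
$\gamma$ of the solid torus is a $(p,q)$-torus knot with rotation number
$3/2$. It is therefore non-degenerate and has Maslov index $3$.
\end{proof}

\begin{proof}[Proof of the corollary]
Suppose that a diffeomorphism from $\Sigma_{p,q}$ onto a strictly convex
hypersurface maps orbits to orbits. Let $\hat\gamma$ be the image of the
core orbit $\gamma$. The differential induces an isomorphism between the
normal bundles of the two foliations by orbits, and this isomorphism
conjugates the linear holonomies. The normal bundles are isomorphic to
the contact bundles. On $S^3$, any two trivializations of a plane bundle
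are homotopic up to a reflection. Therefore
$\vert\rho(\hat\gamma)\vert=\rho(\gamma)=3/2$.

By convexity $\rho(\hat\gamma)$ is positive, and so $\mu(\hat\gamma)=3$.
Since the bridge index is invariant under mirror images, Theorem
\ref{thm1} yields $\min\{p,q\}=b(\hat\gamma)\leq C$.
\end{proof}

Finally, we show that on convex hypersurfaces the Maslov index bounds
neither the genus nor the self-linking number.

\begin{proposition}\label{genus}
For every odd $m\geq3$ there is a strictly convex hypersurface which
carries the $(2,m)$-torus knot as a periodic Reeb orbit of Maslov index
at most $9$. This orbit has genus $(m-1)/2$ and self-linking number $m-2$.
\end{proposition}
\begin{proof}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which vanishes near zero
and equals one on $[1/2,\infty)$. For small $\epsilon>0$ choose a smooth
even convex function $\psi\geq0$ with
$\psi(r)=(m-2)\epsilon\vert r\vert$ for $\vert r\vert\geq\epsilon/2$. For
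$z=\vert z\vert e^{i\phi}\neq0$, the function
$v={\rm Re}(e^{-im\phi/2}w)$ is defined up to sign. Hence
\[G(z,w)=\vert z\vert^2+\vert w\vert^2+\chi(\vert z\vert)\psi(v)\]
is a smooth function on $\IC^2$. On bounded sets, $\psi$ and $\psi'$ are
$O(\epsilon)$. Thus for fixed $m$, the Hessian of $G$ on $B(2)$ is
\[2\,{\rm Id}+\chi\,\psi''(v)\,dv\otimes dv+O(\epsilon).\]
For small $\epsilon$, the level set $\Sigma$ of $G$ through $(1,\epsilon)$
is therefore a strictly convex hypersurface enclosing the origin.

The function $G$ is invariant under the circle action
$(z,w)\mapsto(e^{2it}z,e^{imt}w)$, and
$\nabla G(1,\epsilon)=(2,m\epsilon)$. It follows that
\[\gamma(t)=(e^{2it},\epsilon e^{imt}),\qquad0\leq t\leq2\pi,\]
is an integral curve of $J\nabla G$ and hence a periodic Reeb orbit on
$\Sigma$. Its radial projection to $S^3$ is the closure of the positive
two-strand braid with $m$ crossings. This gives the genus and, by
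Bennequin's formula for closed braids, the self-linking number.

Along $\gamma$ we have $\vert v\vert=\epsilon$ and so $\psi''(v)=0$. As
$\epsilon\to0$, the curve $\gamma$ converges to a twice traversed Hopf
circle, and the Hessian of $G$ along $\gamma$ converges to $2\,{\rm Id}$.
Therefore $\rho(\gamma)$ converges to $4$, the rotation number of that
circle on the round sphere. Consequently $\mu(\gamma)\leq9$ for small
$\epsilon$.
\end{proof}

\end{document}
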